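\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}

\title[The 10/8 inequality on unfolded four-manifolds]{The 10/8 inequality on unfolded four-manifolds: linear boundary terms and sofic covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $W$ be a compact spin $4$-manifold whose boundary has bounded geometry. We show that the $10/8$ inequality holds for $W$ up to a universal constant times the volume of the boundary. We deduce Kato's covering version of the inequality for every sofic group. We also give a non-smoothable $4$-manifold which is detected in this way, although all of its finite covers satisfy the $11/8$ inequality.
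\end{abstract}

\tableofcontents

\section{Introduction}

Finite dimensional approximation of the Seiberg-Witten equations was introduced by Furuta \cite{Furuta}, who used it to prove that a closed smooth spin $4$-manifold $X$ satisfies $b_2(X)\geq \frac{10}{8}|\sigma(X)|$. The additive constant in this inequality has since been improved as far as the method allows \cite{HLSX}.

For a spin $4$-manifold with boundary $Y$, the inequality acquires a correction term depending on $Y$. When $Y$ is a homology sphere, the best possible corrections were studied by Bohr and Lee \cite{BohrLee}, and they are controlled by the K-theory of the Seiberg-Witten Floer spectrum \cite{Manolescu,JLin}. Khandhawit, Lin and Sasahira \cite{KLS} extended this spectrum to $3$-manifolds with $b_1>0$ by means of their unfolded construction.

These results do not say how large the correction can be in terms of the geometry of $Y$. For eta invariants, Cheeger and Gromov \cite{CG} proved a bound which is linear in the volume; see also \cite{Cha}. Our first result is the analogous bound for the $10/8$ inequality.

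\begin{thm}\label{main 1}
There is a universal constant $C$ with the following property. Let $W$ be a compact smooth spin $4$-manifold with boundary $Y$. Let $g$ be a metric on $Y$ with sectional curvature in $[-1,1]$ and injectivity radius at least $1$. Then
\[
b^+(W)\ \geq\ -\frac{\sigma(W)}{8}-C\vol(Y,g).
\]
Consequently, $b_2(W)\geq\frac{10}{8}|\sigma(W)|-2C\vol(Y,g)$.
\end{thm}

Neither $W$ nor $Y$ needs to be connected, and there is no assumption on the homology or the spectrum of $Y$. The linear rate is optimal (Example~\ref{ex sharp}).

As far as we know, earlier geometric bounds come from two sources. The first is Floer theory on hyperbolic rational homology spheres. F.~Lin and Lipnowski \cite{LinLipnowski} and F.~Lin \cite{FLin} bounded Floer-theoretic correction terms under a lower bound for the first eigenvalue on coexact $1$-forms. The second is to cap off $Y$ efficiently and apply Furuta's theorem. The known efficient null-bordisms have superlinear size: see \cite{CT} for polynomial bounds and \cite{CDMW} for nearly linear bounds in the oriented case. Gromov conjectured that linear size is possible. Theorem~\ref{main 1} would follow from the spin version of this conjecture, and we prove it without constructing a null-bordism.

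A linear bound is what one needs in order to pass to infinite covers. Kato \cite{Kato} studied the monopole map on the universal cover of a closed spin $4$-manifold and proposed a covering version of Furuta's inequality, in which $b_2$ is replaced by the $L^2$-Betti number $b_2^{(2)}$. He observed that it holds for residually finite groups, by applying Furuta's theorem to finite covers. We prove it for all sofic groups. This class contains the amenable groups and the residually amenable groups, which may have few finite quotients.

\begin{thm}\label{main 2}
Let $X$ be a closed, connected, smooth spin $4$-manifold, and let $\tilde X\to X$ be a connected regular cover whose deck group $\Gamma$ is sofic. Then
\[
b_2^{(2)}(\tilde X;\Gamma)\ \geq\ \frac{10}{8}\,|\sigma(X)|.
\]
\end{thm}

For an infinite group $\pi_1(X)$, the universal cover satisfies $b_2^{(2)}=\chi(X)+2b_1^{(2)}(\pi_1(X))$. This gives the following improvement of the inequality $\chi\geq|\sigma|$ that comes from the $L^2$-signature theorem (cf.\ \cite{Luck}).

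\begin{cor}\label{cor chi}
Let $X$ be a closed, connected, smooth spin $4$-manifold. Suppose that $\pi_1(X)$ is infinite and sofic, with vanishing first $L^2$-Betti number; for example, it may be any infinite amenable group. Then $\chi(X)\geq\frac{10}{8}|\sigma(X)|$.
\end{cor}

Theorem~\ref{main 2} is strictly stronger than what finite covers can give. In Section~\ref{sec examples} we use it to show that a certain closed topological spin $4$-manifold, with vanishing Kirby-Siebenmann invariant, is not smoothable. Every finite cover of that manifold satisfies the $11/8$ inequality.

The plan of the proof loosely resembles that of \cite{KLS}. In that paper, the group $H^1(Y;\Z)$ acts on the Coulomb slice, and there is in general no finite dimensional approximation compatible with the action. The authors therefore give up the symmetry. They work on the unfolded space, cut it into bounded pieces with staircase functions, approximate each piece separately, and pass to a limit at the end. We treat the deck group $\Gamma$ in a similar way. Instead of seeking a $\Gamma$-equivariant approximation of the monopole map, as in \cite{Kato}, we cut out compact pieces that are locally modelled on $\tilde X$ and approximate on each of them. Within a piece, the connections range over a vector space and are never divided by a gauge group. As a result, harmonic and nearly harmonic $1$-forms on the cut cause no trouble, and no spectral gap is needed. We use none of the theorems of \cite{KLS}.

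The difficulty specific to our problem is that the cost of a cut has to be measured. We reduce this to a linear question about closed self-dual $2$-forms. The Weitzenb\"ock formula controls such a form in $L^1$, while its decay along a neck is an $L^2$ phenomenon. Comparing the two norms loses a factor of $\sqrt{\vol(Y)}$. We recover this factor from Kashin's theorem on almost Euclidean sections of $\ell^1$. The reduction itself normalizes the spinor by its $L^2$-norm, as in \cite{HW}, and leads to an inequality for self-dual forms similar to those of LeBrun \cite{LeBrun}.

\begin{rmk}
We do not prove Kato's inequality for non-sofic groups. Also, Theorem~\ref{main 1} is a statement about fillings. It does not bound the Fr\o yshov invariant or Manolescu's invariant $\kappa$ themselves.
\end{rmk}

Section~\ref{sec setup} sets up the Dirac operator, and Section~\ref{sec analysis} contains the estimate for self-dual forms. Section~\ref{sec top} recalls the topological facts we need. Theorem~\ref{main 1} is proved in Section~\ref{sec construction} and Theorem~\ref{main 2} in Section~\ref{sec cover}. Section~\ref{sec examples} gives the examples.

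\section{The Dirac operator on a manifold with a neck}\label{sec setup}

Let $W$, $Y$ and $g$ be as in Theorem~\ref{main 1}. If $Y$ is empty, the theorem is Furuta's, so we assume that $Y\neq\emptyset$. The letter $C$ denotes a universal constant and $C_W$ denotes a constant that may depend on $W$ and its metric. Both may change from line to line.

By the smoothing theorem of \cite{BMR} (see also \cite[Section~2]{CG}), we can replace $g$ by a uniformly bi-Lipschitz metric for which every covariant derivative of the curvature has a universal bound. The injectivity radius remains universally bounded below. After rescaling by a universal factor, we may assume that the injectivity radius is at least $10$ and that the scalar curvature lies in $[-1,1]$. These changes multiply the volume by a bounded factor. We write $V=\vol(Y)$.

Extend $g$ to a metric on $W$ which is a product on a collar of length $1$. For $T\geq2$, attach a neck to obtain
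\[
W_T=([0,T]\times Y)\cup W .
\]
The neck coordinate $t$ increases inwards, so $\partial W_T=\{0\}\times Y$ and the collar of $W$ is $[T,T+1]\times Y$. Let $s$ be the scalar curvature of $W_T$ and put
\[
S=\max(0,-s/4).
\]
Then $S\leq\frac14$ on the neck. We have no control of $S$ on $W$.

On the neck, the Dirac operator $D\colon\Gamma(S^+)\to\Gamma(S^-)$ has the form $\rho(dt)(\partial_t+D_Y)$. Here $\rho$ is Clifford multiplication and $D_Y$ is the Dirac operator of $Y$. Both $D$ and $D_Y$ are quaternionic linear.

\begin{lem}\label{lem counting}
The operator $D_Y$, and the operator $*d$ on coclosed $1$-forms, have at most $CV$ eigenvalues in $[-2,2]$, counted with multiplicity. Moreover, the eta invariants of $D_Y$ and of the odd signature operator satisfy
\[
|\eta(D_Y)|+|\eta_{\rm sign}(Y)|\leq CV .
\]
\end{lem}

\begin{proof}
If $f$ lies in the span of the eigenvectors in question, then local elliptic estimates give $|f(y)|\leq C\|f\|_{L^2}$ at every point $y$. Hence an orthonormal basis $\{f_i\}$ of this span satisfies $\sum_i|f_i(y)|^2\leq C$, and we integrate over $Y$. The linear bound for eta invariants in bounded geometry is due to Cheeger and Gromov \cite{CG} for the signature operator and to Ramachandran \cite[Section~3]{Ramachandran} for Dirac operators.
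\end{proof}

\begin{defi}
Let $H\subset L^2_1(W_T;S^+)$ be the space of spinors whose boundary value lies in the closed span of the eigenvectors of $D_Y$ with eigenvalue less than $-2$.
\end{defi}

This differs from the boundary condition of \cite{APS} by a finite dimensional space. Thus $D\colon H\to L^2(W_T;S^-)$ is a quaternionic Fredholm operator, and it satisfies the elliptic estimate
\[
\|\psi\|_{L^2_1}\leq C_{W,T}\bigl(\|D\psi\|_{L^2}+\|\psi\|_{L^2}\bigr).
\]
Let $k$ be its quaternionic index.

\begin{lem}\label{lem index}
We have $|2k+\sigma(W)/8|\leq CV$.
\end{lem}

\begin{proof}
Let $e$ be the number of eigenvalues of $D_Y$ in $[-2,0)$. The index theorems of \cite{APS} give
\[
2k=-\frac1{24}\int_{W_T}p_1-\frac{\dim_{\mathbb C}\ker D_Y+\eta(D_Y)}{2}-e,
\qquad
\sigma(W)=\frac13\int_{W_T}p_1-\eta_{\rm sign}(Y).
\]
Now apply Lemma~\ref{lem counting}.
\end{proof}

Let $\Omega^1_c$ be the space of smooth real $1$-forms with compact support in the interior of $W_T$. For $a\in\Omega^1_c$, put $\nabla_a=\nabla+ia$ and $D_a=D+i\rho(a)$. For a positive spinor $\psi$, define a real self-dual form $q(\psi)$ by
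\[
\langle q(\psi),\omega\rangle=\langle i\rho(\omega)\psi,\psi\rangle\qquad(\omega\in\Lambda^+).
\]
With the convention $\rho(e^1\wedge e^2)=\rho(e^1)\rho(e^2)$, we have pointwise
\begin{equation}\label{eq q}
|q(\psi)|=\sqrt2\,|\psi|^2,\qquad |\nabla q(\psi)|\leq C|\psi|\,|\nabla_a\psi| .
\end{equation}
The group $Pin(2)=S^1\cup jS^1$ acts on spinors through the quaternionic structure. We have $q(e^{i\theta}\psi)=q(\psi)$, $q(j\psi)=-q(\psi)$ and $D_{-a}(j\psi)=jD_a\psi$.

\begin{lem}\label{lem weitz}
Suppose that $a\in\Omega^1_c$ and $\psi\in H$ satisfy $D_a\psi=0$. Then
\begin{equation}\label{eq weitz}
\|\nabla_a\psi\|_{L^2}^2+2\int_{\partial W_T}|\psi|^2+\int_{W_T}\langle d^+a,q(\psi)\rangle\ \leq\ \int_{W_T}S|\psi|^2 ,
\end{equation}
and
\begin{equation}\label{eq trace}
\int_{[0,1]\times Y}|\psi|^2\ \leq\ \|\nabla_a\psi\|_{L^2}^2+2\int_{\partial W_T}|\psi|^2 .
\end{equation}
\end{lem}

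\begin{proof}
The Weitzenb\"ock formula reads $D_a^*D_a=\nabla_a^*\nabla_a+\frac s4+i\rho(d^+a)$. Since $a$ vanishes near the boundary, integration by parts gives
\[
\|D_a\psi\|^2_{L^2}=\|\nabla_a\psi\|^2_{L^2}+\int_{W_T}\Bigl(\frac s4|\psi|^2+\langle d^+a,q(\psi)\rangle\Bigr)-\int_{\partial W_T}\langle D_Y\psi,\psi\rangle .
\]
By the definition of $H$, the last term, including its sign, is at least $2\int_{\partial W_T}|\psi|^2$. This proves \eqref{eq weitz}. For $0\leq t\leq1$, we have
\[
|\psi(t,y)|^2\leq2|\psi(0,y)|^2+2t\int_0^1|\nabla_a\psi(\tau,y)|^2\,d\tau .
\]
Integrating over $[0,1]\times Y$ gives \eqref{eq trace}.
\end{proof}

\section{Analysis of closed self-dual forms}\label{sec analysis}

Let $Z_T\subset L^1(W_T;\Lambda^+)$ be the space of integrable self-dual forms which are closed in the interior of $W_T$. Such forms are harmonic, and hence smooth in the interior. This section is devoted to the following statement.

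\begin{pro}\label{pro linear}
There are $T\geq2$, an integer $m\leq b^+(W)+CV$, and a continuous linear map $\Theta\colon L^1(W_T;\Lambda^+)\to\R^m$ with the following property. If $\omega\in Z_T$ satisfies $\Theta(\omega)=0$ and
\begin{equation}\label{eq key}
\int_{[0,1]\times Y}|\omega|\ \leq\ \int_{W_T}S|\omega| ,
\end{equation}
then $\omega=0$.
\end{pro}

We prove it after two lemmas. On the neck and the collar, write $\omega=dt\wedge b+*b$, where $b(t)$ is a $1$-form on $Y$. Then $|\omega|=\sqrt2|b|$, and $\omega$ is closed if and only if
\[
d^*b=0,\qquad \dot b=-Lb,\qquad\text{where }L=-*d .
\]
Decompose $b=b_++b_0+b_-$ according to the spectrum of $L$ in $(1,\infty)$, $[-1,1]$ and $(-\infty,-1)$. Writing $\|\cdot\|$ for the norm of $L^2(Y)$, we have for $0<t\leq t'\leq T+1$
\begin{equation}\label{eq decay}
\|b_+(t')\|\leq e^{-(t'-t)}\|b_+(t)\|,\qquad \|b_-(t)\|\leq e^{-(t'-t)}\|b_-(t')\| .
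\end{equation}

\subsection{The estimate near the boundary}
We use the following result from the geometry of normed spaces.

\begin{thm}[Kashin \cite{Kashin}, Garnaev and Gluskin \cite{GG}]\label{thm kashin}
For all integers $1\leq n\leq N$, there is a subspace of $\R^N$ of codimension at most $n$ on which
\[
\|x\|_{\ell^2}\leq C\sqrt{\frac{1+\log(N/n)}{n}}\;\|x\|_{\ell^1}.
\]
\end{thm}

Since $1+\log(N/n)\leq N/n$, the factor on the right is at most $C\sqrt N/n$. In the next proof we apply the theorem to one frequency at a time, as is customary in the theory of widths.

\begin{lem}\label{lem width}
There are at most $CV$ linear functionals on $Z_T$, continuous for the $L^1$-norm, such that every $\omega$ in their common kernel satisfies
\[
\sqrt V\,\|b(\tfrac12)\|\ \leq\ \frac18\int_{[0,1]\times Y}|\omega| .
\]
\end{lem}

\begin{proof}
Put $I=\int_{[0,1]\times Y}|\omega|$. Choose a maximal $1$-separated set $y_1,\dots,y_N$ in $Y$. Then $V/C\leq N\leq CV$, and each point lies in at most $C$ of the balls $B(y_i,3)$. Choose a partition of unity $\{\chi_i\}$ subordinate to the balls $B(y_i,2)$, with universally bounded derivatives of every order.

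Using normal coordinates at $y_i$, regard $\chi_i\,b(\frac12)$ as a smooth $\R^3$-valued function on the torus $(\R/2\pi\Z)^3$. List a real Fourier basis $e_1,e_2,\dots$ of such functions in order of nondecreasing frequency. Let $x_{i,r}$ be the coefficient of $e_r$ in $\chi_i\,b(\frac12)$, and put
\[
x^{(r)}=(x_{1,r},\dots,x_{N,r})\in\R^N .
\]
The frequency of $e_r$ grows like $r^{1/3}$. Together with interior estimates for the harmonic form $\omega$, this gives
\[
|x_{i,r}|\leq Cr^{-4}\,\|\chi_i\,b(\tfrac12)\|_{C^{12}}\leq Cr^{-4}\int_{[0,1]\times B(y_i,3)}|\omega| .
\]
In particular, each $x_{i,r}$ is continuous for the $L^1$-norm. Summing over $i$, and using bounded overlap and Parseval's identity, we obtain
\begin{equation}\label{eq l1l2}
\|x^{(r)}\|_{\ell^1}\leq Cr^{-4}I,\qquad \|b(\tfrac12)\|\leq C\sum_{r\geq1}\|x^{(r)}\|_{\ell^2}.
\end{equation}

Fix a positive integer $r_0$ and impose the following conditions.
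\begin{enumerate}[(i)]
\item For $r\leq r_0$, we require $x^{(r)}=0$.
\item For $r_0<r\leq\sqrt N$, we require $x^{(r)}$ to lie in the subspace given by Theorem~\ref{thm kashin} with $n=\lfloor N/r^2\rfloor$.
\end{enumerate}
These are at most $r_0N+\sum_{r>r_0}N/r^2\leq(r_0+1)N$ linear conditions. In case (ii) we have $n\geq N/(2r^2)$, so
\[
\|x^{(r)}\|_{\ell^2}\leq Cr^2N^{-1/2}\|x^{(r)}\|_{\ell^1}.
\]
The same inequality holds without any condition when $r>\sqrt N$, because $\|x\|_{\ell^2}\leq\|x\|_{\ell^1}$. By \eqref{eq l1l2},
\[
\sqrt V\,\|b(\tfrac12)\|\leq C\sum_{r>r_0}r^{-2}I\leq\frac{C}{r_0}I .
\]
It remains to take for $r_0$ a sufficiently large universal constant.
\end{proof}

\subsection{The estimate in the interior}
Let $\mathcal H$ be the space of square integrable closed self-dual forms on the manifold $((-\infty,T]\times Y)\cup W$. Up to translation of $t$, this manifold does not depend on $T$. By \cite[Proposition~4.9]{APS}, we have $\dim\mathcal H=b^+(W)$.

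\begin{lem}\label{lem core}
Suppose that $\omega\in Z_T$ satisfies $b_0=0$ and $\int_W\langle\omega,h\rangle=0$ for all $h\in\mathcal H$. Then
\[
\|b_-(T)\|\ \leq\ \|\omega\|_{L^2(W)}\ \leq\ C_W\|b_+(T-1)\| ,
\]
where $C_W$ does not depend on $T$.
\end{lem}

\begin{proof}
By \eqref{eq decay}, the function $\|b_-(t)\|$ is nondecreasing. Integrating its square over $[T,T+1]$ gives the first inequality.

The second inequality only involves the restriction of $\omega$ to $W'=([T-1,T]\times Y)\cup W$, and $W'$ does not depend on $T$. If it fails, there are closed self-dual forms $\omega_n$ on $W'$ satisfying the two hypotheses, with $\|\omega_n\|_{L^2(W)}=1$ and $\|b_{n,+}(T-1)\|\to0$. By \eqref{eq decay} and the first inequality, they are bounded in $L^2(W')$. Since they are harmonic, a subsequence converges smoothly on compact subsets of the interior of $W'$, and in particular on $W$.

The limit $\omega$ has $\|\omega\|_{L^2(W)}=1$ and $b_+=b_0=0$. It therefore extends to a closed self-dual form which decays exponentially as $t\to-\infty$, that is, to an element of $\mathcal H$. But $\omega$ is orthogonal to $\mathcal H$ over $W$, so $\|\omega\|_{L^2(W)}=0$. This is a contradiction.
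\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro linear}]
We impose three sets of conditions on $\omega\in Z_T$:
\begin{enumerate}[(a)]
\item $b_0(\frac12)=0$, which implies $b_0\equiv0$;
\item $\int_W\langle\omega,h\rangle=0$ for all $h\in\mathcal H$;
\item the conditions of Lemma~\ref{lem width}.
\end{enumerate}
By Lemma~\ref{lem counting}, there are $m\leq b^+(W)+CV$ of them. Each is given by a functional on $Z_T$ which is continuous for the $L^1$-norm. By the Hahn-Banach theorem, these functionals extend to a continuous map $\Theta$ on $L^1(W_T;\Lambda^+)$.

Let $\omega\in Z_T$ satisfy $\Theta(\omega)=0$. On the neck we have $S\leq\frac14$, so the Cauchy-Schwarz inequality and \eqref{eq decay} give
\[
\int_{[1,T]\times Y}S|\omega|\leq\sqrt V\int_1^T\bigl(\|b_+(t)\|+\|b_-(t)\|\bigr)\,dt\leq\sqrt V\bigl(\|b_+(1)\|+\|b_-(T)\|\bigr).
\]
We also have $\int_WS|\omega|\leq C_W\|\omega\|_{L^2(W)}$. By Lemma~\ref{lem core} and \eqref{eq decay},
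\[
\int_{W_T\setminus([0,1]\times Y)}S|\omega|\ \leq\ \bigl(\sqrt V+C_We^{-T}\bigr)\|b_+(1)\| .
\]
Now fix $T$ so large that $C_We^{-T}\leq\sqrt V$. Put $I=\int_{[0,1]\times Y}|\omega|$. Since $\|b_+(1)\|\leq\|b(\frac12)\|$, Lemma~\ref{lem width} bounds the right hand side by $I/4$. The integral of $S|\omega|$ over $[0,1]\times Y$ is also at most $I/4$.

Thus \eqref{eq key} implies $I\leq I/2$, so $I=0$. Then $b_+=0$, and Lemma~\ref{lem core} shows that $\omega|_W=0$ and $b_-=0$. Hence $\omega=0$.
\end{proof}

\section{Topological preliminaries}\label{sec top}

\subsection{Equivariant maps}
Let $\HH$ be the standard representation of $Pin(2)$. Let $\tilde\R$ be the real line on which $S^1$ acts trivially and $j$ acts by $-1$. The next lemma is the topological step of Furuta's proof \cite{Furuta}. We recall the argument.

\begin{lem}\label{lem BU}
If $0\leq m<2k$, then every continuous $Pin(2)$-equivariant map from the unit sphere of $\HH^{y+k}$ to $\HH^y\oplus\tilde\R^m$ has a zero.
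\end{lem}

\begin{proof}
A map without zeros extends radially to a proper equivariant map $F\colon\HH^{y+k}\to\HH^y\oplus\tilde\R^m$ with $F(0)=0$. Then $F\times F$ is a proper equivariant map between the complexifications $E$ and $E'$ of these representations. It pulls back the K-theory Thom class of $E'$ to $\alpha$ times that of $E$, for some $\alpha\in R(Pin(2))$. Restricting to the origin gives $\lambda_{-1}(E')=\alpha\,\lambda_{-1}(E)$. Evaluating characters at $j$ gives
\[
2^{2y+m}=\alpha(j)\,2^{2y+2k}.
\]
Since $\alpha(j)$ is an algebraic integer, we get $m\geq2k$.
\end{proof}

\subsection{Sofic groups and $L^2$-Betti numbers}

\begin{defi}[cf.\ \cite{Weiss}]
A countable group $\Gamma$ is \emph{sofic} if there are nonempty finite sets $\Omega_n$ and maps $\theta_n\colon\Gamma\to\operatorname{Sym}(\Omega_n)$ with the following properties:
\begin{enumerate}[(i)]
\item for all $g,h\in\Gamma$, we have $\theta_n(gh)x=\theta_n(g)\theta_n(h)x$ for all but $o(|\Omega_n|)$ points $x$;
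\item for all $g\neq1$, the permutation $\theta_n(g)$ has $o(|\Omega_n|)$ fixed points.
\end{enumerate}
\end{defi}

Let $\tilde K$ be a regular $\Gamma$-cover of a finite simplicial complex $K$, and let $\tilde\Delta$ be the combinatorial Laplacian on its square summable $2$-cochains. For a $\Gamma$-equivariant operator, the trace $\tr_\Gamma$ is the sum of the diagonal entries over one lift of each $2$-simplex of $K$. By definition, $b_2^{(2)}(\tilde K;\Gamma)$ is the trace of the orthogonal projection onto $\ker\tilde\Delta$; see \cite{Luck}. If $M>\|\tilde\Delta\|$, the spectral theorem gives
\begin{equation}\label{eq l2}
b_2^{(2)}(\tilde K;\Gamma)=\lim_{l\to\infty}\tr_\Gamma\,(1-\tilde\Delta/M)^l .
\end{equation}

\section{Construction of approximate solutions}\label{sec construction}

Fix $T$, $m$ and $\Theta$ as in Proposition~\ref{pro linear}. We solve a version of the Seiberg-Witten equations in which the curvature equation is projected to a finite dimensional space. No gauge fixing is involved.

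\begin{pro}\label{pro solution}
Suppose that $m<2k$. Let $B\subset d^+\Omega^1_c$ be a finite dimensional subspace, let $\Pi_B$ be the $L^2$-orthogonal projection onto $B$, and let $R>0$. Then there are $\psi\in H$ and $a\in\Omega^1_c$ such that
\begin{equation}\label{eq approx}
\|\psi\|_{L^2}=1,\qquad D_a\psi=0,\qquad d^+a=R\,\Pi_Bq(\psi),\qquad\Theta(q(\psi))=0 .
\end{equation}
\end{pro}

\begin{proof}
Choose a linear map $G\colon B\to\Omega^1_c$ with $d^+G=\mathrm{id}$, and put $a(\psi)=R\,G\,\Pi_Bq(\psi)$. The map $q$ is continuous from $L^2$ to $L^1$. The projection $\Pi_B$ is continuous on $L^1$, since $B$ consists of smooth forms. Thus $a(\psi)$ depends continuously on $\psi\in L^2$. When $\|\psi\|_{L^2}=1$, it lies in a fixed bounded subset of the finite dimensional space $G(B)$.

Regard $D$ as a closed operator on $L^2$ with domain $H$. For $\mu>0$, let $H_\mu$ and $H'_\mu$ be the spans of the eigenvectors of $D^*D$ and $DD^*$ with eigenvalue at most $\mu$. These are finite dimensional quaternionic spaces, with $D(H_\mu)\subset H'_\mu$ and $\dim_\HH H_\mu-\dim_\HH H'_\mu=k$. Let $p_\mu$ be the orthogonal projection onto $H'_\mu$. The map
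\[
\psi\longmapsto\Bigl(D\psi+p_\mu\bigl(i\rho(a(\psi))\psi\bigr),\ \Theta(q(\psi))\Bigr)
\]
from the unit sphere of $H_\mu$ to $H'_\mu\oplus\tilde\R^m$ is $Pin(2)$-equivariant. By Lemma~\ref{lem BU}, it has a zero $\psi_\mu$.

The norms $\|D\psi_\mu\|_{L^2}$ are bounded independently of $\mu$, so the $\psi_\mu$ are bounded in $L^2_1$. Along a sequence $\mu\to\infty$, they converge to some $\psi\in H$, weakly in $L^2_1$ and strongly in $L^2$. Then $q(\psi_\mu)\to q(\psi)$ in $L^1$, and $a(\psi_\mu)\to a(\psi)$ smoothly. Since $p_\mu$ converges strongly to the identity, the pair $(a(\psi),\psi)$ satisfies \eqref{eq approx}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main 1}]
We claim that $m\geq2k$. Suppose not. Choose finite dimensional subspaces $B_1\subset B_2\subset\cdots$ whose union is dense in $d^+\Omega^1_c$ for the supremum norm. Let $(a_n,\psi_n)$ be given by Proposition~\ref{pro solution} with $B=B_n$ and $R=n$. Put $\omega_n=q(\psi_n)$. Since $\int\langle d^+a_n,\omega_n\rangle=n\|\Pi_{B_n}\omega_n\|^2_{L^2}$, inequality \eqref{eq weitz} becomes
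\begin{equation}\label{eq energy}
\|\nabla_{a_n}\psi_n\|^2_{L^2}+2\int_{\partial W_T}|\psi_n|^2+n\|\Pi_{B_n}\omega_n\|^2_{L^2}\ \leq\ \int_{W_T}S|\psi_n|^2\ \leq\ \max S .
\end{equation}
By \eqref{eq q}, we have $\|\omega_n\|_{L^1}=\sqrt2$, and the $\nabla\omega_n$ are bounded in $L^1$. By the Rellich theorem, a subsequence of the $\omega_n$ converges in $L^1$ to a self-dual form $\omega$. It satisfies $\|\omega\|_{L^1}=\sqrt2$ and $\Theta(\omega)=0$.

If $\beta\in B_l$ and $n\geq l$, then
\[
\int\langle\omega_n,\beta\rangle=\int\langle\Pi_{B_n}\omega_n,\beta\rangle ,
\]
which tends to $0$ by \eqref{eq energy}. By density, $\int\langle\omega,d^+a\rangle=0$ for every $a\in\Omega^1_c$. Hence $\omega$ is coclosed in the interior of $W_T$. Being self-dual, it is also closed, so $\omega\in Z_T$.

Finally, \eqref{eq trace} and \eqref{eq energy} give $\int_{[0,1]\times Y}|\psi_n|^2\leq\int_{W_T}S|\psi_n|^2$. Multiplying by $\sqrt2$ and passing to the limit, we see that $\omega$ satisfies \eqref{eq key}. Proposition~\ref{pro linear} now gives $\omega=0$, which contradicts $\|\omega\|_{L^1}=\sqrt2$. This proves the claim.

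By Lemma~\ref{lem index},
\[
b^+(W)+CV\ \geq\ m\ \geq\ 2k\ \geq\ -\frac{\sigma(W)}8-CV ,
\]
which is the first inequality of the theorem. For the second, orient $W$ so that $\sigma(W)\leq0$ and use $b_2\geq b^++b^-=2b^+-\sigma$.
\end{proof}

\section{The covering inequality}\label{sec cover}

Let $\tilde X\to X$ and $\Gamma$ be as in Theorem~\ref{main 2}. Orient $X$ so that $\sigma(X)\leq0$. Fix a metric on $X$ and a smooth triangulation $K$ with ordered vertex set $K^0$. Fix a sofic approximation $(\Omega_n,\theta_n)$ of $\Gamma$, and put $d_n=|\Omega_n|$. In this section, constants may depend on $X$, its metric and $K$, but not on $n$.

\subsection{Finite models of the cover}
Choose a lift to $\tilde X$ of each vertex of $K$. The lifted triangulation $\tilde K$ then has vertex set $K^0\times\Gamma$. For each edge $vw$ of $K$ with $v<w$, there is an element $g_{vw}\in\Gamma$ such that the lifts of this edge join $(v,g)$ to $(w,g_{vw}g)$.

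Define a complex $K_n$ with vertex set $K^0\times\Omega_n$ as follows. Its edges join $(v,x)$ to $(w,\theta_n(g_{vw})x)$. Its simplices are the sets of pairwise adjacent vertices which project to a simplex of $K$. The projection $\pi\colon K_n\to K$ is a covering of degree $d_n$ on $1$-skeleta, and each simplex of $K$ has at most $d_n$ lifts.

Fix an edge path in $K$. By the definition of a sofic approximation, for all but $o(d_n)$ initial points its lift to $K_n$ is closed if and only if its lift to $\tilde K$ is closed. There are finitely many paths of any given length, so we obtain the following property.
\begin{equation}\label{eq BS}
\parbox{0.85\textwidth}{For each $r$, all but $o(d_n)$ vertices of $K_n$ have an $r$-ball which is isomorphic, over $K$, to an $r$-ball in $\tilde K$.}
\end{equation}

Call a vertex of $K_n$ \emph{good} if $\pi$ maps its closed star isomorphically onto the closed star of its image. By \eqref{eq BS}, only $o(d_n)$ vertices are not good. Let $U_n\subset|K_n|$ be the union of the open stars of the good vertices. Then $\pi\colon U_n\to X$ is a local homeomorphism, so $U_n$ inherits a smooth structure, a metric and a spin structure. Moreover, $U_n$ deformation retracts onto the full subcomplex $K_n'\subset K_n$ spanned by the good vertices.

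The next lemma is the easy half of the approximation theorem for $L^2$-Betti numbers, which goes back to Kazhdan.

\begin{lem}\label{lem kazhdan}
We have $\limsup_{n\to\infty}b_2(U_n)/d_n\leq b_2^{(2)}(\tilde X;\Gamma)$.
\end{lem}

\begin{proof}
Let $\Delta_n$ be the Laplacian on the $2$-cochains of $K'_n$. The degrees of the vertices are bounded, so there is a number $M$ exceeding $\|\tilde\Delta\|$ and every $\|\Delta_n\|$. For each $l$, we have
\[
b_2(U_n)=\dim\ker\Delta_n\leq\tr\,(1-\Delta_n/M)^l .
\]
A diagonal entry of $(1-\Delta_n/M)^l$ lies in $[0,1]$, and it depends only on a ball whose radius is determined by $l$. Property \eqref{eq BS} also holds for $K'_n$, because only $o(d_n)$ vertices have been removed. Hence
\[
\frac1{d_n}\tr\,(1-\Delta_n/M)^l\longrightarrow\tr_\Gamma\,(1-\tilde\Delta/M)^l .
\]
Now let $l\to\infty$ and use \eqref{eq l2}.
\end{proof}

\subsection{Cutting out compact pieces}
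Let $\{\chi_v\}_{v\in K^0}$ be a smooth partition of unity on $X$, with $\chi_v$ compactly supported in the open star of $v$. For $A\subset K^0$, put $f_A=\sum_{v\in A}\chi_v$. Choose $c\in(0,1)$ which is a regular value of each of these finitely many functions.

For a good vertex $(v,x)$, let $\chi_{v,x}$ be the function on $U_n$ which equals $\chi_v\circ\pi$ on the open star of $(v,x)$ and vanishes elsewhere. Define
\[
f_n=\sum_{(v,x)\text{ good}}\chi_{v,x},\qquad W_n=f_n^{-1}([c,\infty))\subset U_n .
\]
The function $f_n$ plays the role of the staircase functions of \cite{KLS}. The point of this choice is that the cut has only finitely many local models.

\begin{lem}\label{lem pieces}
The set $W_n$ is a compact smooth spin $4$-manifold with the following properties:
\begin{enumerate}[(i)]
\item the induced metric on $\partial W_n$ has bounded curvature and injectivity radius bounded below, uniformly in $n$;
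\item $\vol(\partial W_n)=o(d_n)$;
\item $\sigma(W_n)=d_n\,\sigma(X)+o(d_n)$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $W_n$ is closed in the union of the supports of the $\chi_{v,x}$, so it is compact. On the open star of a good vertex $(v,x)$, we have $f_n=f_A\circ\pi$, where $A$ is the set of projections of the good vertices in the closed star. Thus $c$ is a regular value of $f_n$.

There is $r_1>0$ such that, for every $v$, the $r_1$-neighborhood of the support of $\chi_v$ lies in the open star of $v$. Every point of $\partial W_n$ lies in the support of some $\chi_{v,x}$. On the $r_1$-ball about such a point, $\pi$ is therefore an isometry which identifies $W_n$ with one of the finitely many domains $f_A^{-1}([c,\infty))\subset X$. This proves (i). It also gives uniform bounds for all derivatives of the curvature and of the second fundamental form of $\partial W_n$.

On a simplex whose vertices are all good, we have $f_n=1$. Hence $\partial W_n$ is contained in the $o(d_n)$ simplices which have a vertex that is not good, and it has bounded volume in each of them. This proves (ii).

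For the same reason, $W_n$ contains $d_n-o(d_n)$ lifts of each $4$-simplex of $K$, out of at most $d_n$. Therefore
\[
\frac13\int_{W_n}p_1=d_n\,\sigma(X)+o(d_n).
\]
Deform the metric to a product near $\partial W_n$, by interpolating in normal coordinates on a collar of fixed small width. The curvature remains uniformly bounded, so the integral changes by $O(\vol(\partial W_n))$. By the bound of Cheeger and Gromov, $\eta_{\rm sign}(\partial W_n)$ is also $O(\vol(\partial W_n))$. The signature theorem of \cite{APS} and (ii) now give (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main 2}]
By Lemma~\ref{lem pieces}, we can apply Theorem~\ref{main 1} to $W_n$ after rescaling the metric by a factor independent of $n$. We obtain
\[
b^+(W_n)\geq-\frac{\sigma(W_n)}{8}-o(d_n).
\]
Intersection numbers in $W_n$ can be computed in $U_n$, so $b^+(W_n)+b^-(W_n)\leq b_2(U_n)$. Hence
\[
b_2(U_n)\ \geq\ 2b^+(W_n)-\sigma(W_n)\ \geq\ \frac{10}8\,d_n\,|\sigma(X)|-o(d_n).
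\]
Divide by $d_n$ and apply Lemma~\ref{lem kazhdan}.
\end{proof}

\begin{rmk}
Soficity gives no relation between the size $d_n$ of the model and the rate at which $\vol(\partial W_n)/d_n$ tends to zero. An error term of order $V\log V$ in Theorem~\ref{main 1} would therefore not suffice for this argument.
\end{rmk}

\section{Examples}\label{sec examples}

\subsection{The linear rate}

\begin{ex}\label{ex sharp}
Let $W$ be the boundary connected sum of $n$ copies of the negative definite $E_8$ plumbing. Then $W$ is spin, with $b^+(W)=0$ and $\sigma(W)=-8n$. Its boundary is a connected sum of $n$ Poincar\'e spheres, arranged in a chain. It can be assembled from copies of a punctured and a twice punctured Poincar\'e sphere with fixed metrics. Hence it has a metric as in Theorem~\ref{main 1} with volume $O(n)$. The error term in that theorem therefore cannot be replaced by a sublinear function of the volume.
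\end{ex}

\subsection{A manifold which finite covers do not detect}

Consider the Baumslag-Solitar group $Q=\langle u,t\mid tu^2t^{-1}=u^3\rangle$ and the element $z=[u,tut^{-1}]$. By Britton's lemma, $z\neq1$. Since $Q$ is torsion-free, $z$ has infinite order.

On the other hand, $z$ dies in every finite quotient of $Q$. Indeed, in such a quotient $u^2$ and $u^3$ have the same order, so the order of $u$ is prime to $6$. Then $u$ is a power of $u^2$, and hence $tut^{-1}$ is a power of $u$.

Define
\[
\Gamma=\langle\,u,t,s_1,\dots,s_4\mid tu^2t^{-1}=u^3,\ [s_i,z]=1\ (1\leq i\leq4)\,\rangle .
\]
This group is obtained from $\Z$ by five successive HNN extensions over infinite cyclic subgroups. Such extensions preserve soficity \cite{CD}. They also preserve the vanishing of all $L^2$-Betti numbers, by the Mayer-Vietoris sequence \cite{Luck}. Thus $\Gamma$ is infinite and sofic, and $b_1^{(2)}(\Gamma)=0$.

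Let $X_0$ be the boundary of a parallelizable $5$-dimensional handlebody with one $0$-handle, six $1$-handles and five $2$-handles, realizing this presentation. Then $X_0$ is spin, with $\pi_1(X_0)=\Gamma$ and $\chi(X_0)=\sigma(X_0)=0$. Let $E$ be Freedman's $E_8$ manifold \cite{Freedman}, and put
\[
M=X_0\,\#\,E\,\#\,E .
\]

\begin{pro}
The closed topological spin $4$-manifold $M$ has vanishing Kirby-Siebenmann invariant and is not smoothable. Every connected finite cover $M'$ of $M$ satisfies $b_2(M')\geq\frac{11}8|\sigma(M')|$.
\end{pro}

\begin{proof}
The Kirby-Siebenmann invariant is additive under connected sum and takes values in $\Z/2$, so it vanishes for $M$. We have $\chi(M)=|\sigma(M)|=16$. A smooth structure on $M$ would therefore contradict Corollary~\ref{cor chi}.

Let $M'$ be a connected cover of degree $d$. Its fundamental group contains the normal closure of $z$, since $z$ dies in every finite quotient of $\Gamma$. It therefore surjects onto a subgroup of index $d$ in
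\[
\Gamma/\langle\!\langle z\rangle\!\rangle=\bigl(Q/\langle\!\langle z\rangle\!\rangle\bigr)*F_4 .
\]
Realize this free product as the fundamental group of a wedge of a connected complex $P$ with four circles. In the corresponding $d$-fold cover, collapse each component of the preimage of $P$ to a point. The result is a connected graph with $4d$ edges and at most $d$ vertices. Hence $b_1(M')\geq3d+1$, and
\[
b_2(M')=\chi(M')-2+2b_1(M')\geq22d=\tfrac{11}8|\sigma(M')| .\qedhere
\]
\end{proof}

In particular, the intersection form of each finite cover of $M$ is, up to sign, that of a connected sum of $K3$ surfaces and copies of $S^2\times S^2$.

\end{document}
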